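# A Subquadratic Exponent for Integer Programs with Few Constraints and Upper Bounds, with Applications in Covering and Closest String

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider integer programs $\min\{c\cdot x: Ax=b,\ l\le x\le u,\ x\in\mathbb Z^n\}$, where $A$ has $m$ rows and entries of absolute value at most $\Delta$. Eisenbrand and Weismantel solved them in time $(2m\Delta)^{O(m^2)}$ times a polynomial in the input length. Whether the quadratic exponent is necessary has remained open. Rohwedder and Węgrzycki showed that the same barrier is shared by several covering, packing and string problems, and formulated it as the ILP Hypothesis.

We give a deterministic algorithm with running time $(2m\Delta)^{O(m^{3/2})}$ times a polynomial in the input length, for an arbitrary linear objective. This refutes the ILP Hypothesis. The proof applies the Steinitz Lemma in a space with additional coordinates, and replaces long stretches of the resulting walk by other variables with the same effect.

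As applications, weighted Set Multicover on $m$ elements, discrepancy minimization for $m$ sets, and Closest String for $m$ binary strings are solvable in time $2^{O(m^{3/2}\log m)}$ times a polynomial.

## 1 Introduction

Integer programs (IPs) with many variables but few constraints are a standard tool in parameterized algorithms. They include multidimensional knapsack, and they are what remains of a block-structured IP when only the linking rows are kept. We study
$$\min\{c\cdot x:\ Ax=b,\ l\le x\le u,\ x\in\mathbb Z^n\}.\tag{1}$$
All data are integral, $A$ has $m$ rows, and $\Delta\ge1$ bounds the absolute values of its entries. We write $|I|$ for the input length and put
$$\mu=2m\Delta .$$

If the variables are only required to be nonnegative, the problem is solvable in time $\mu^{O(m)}|I|^{O(1)}$ [7, 10]. With upper bounds, the best running time known to us is $\mu^{O(m^2)}|I|^{O(1)}$ [7]. Whether the square is necessary is an open problem; see [13, 19]. We show that it is not: **IP (1) is solvable in time $\mu^{O(m^{3/2})}|I|^{O(1)}$** (Theorem 2).

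The question matters for two reasons.

On the side of applications, Rohwedder and Węgrzycki [19] proved that a running time of $2^{O(m^{2-\varepsilon})}\mathrm{poly}(n)$, for some $\varepsilon>0$, is attainable either for all or for none of the following problems:

- IPs with binary variables and $m$ constraints with 0/1 coefficients;
- Set Multicover and its packing counterpart;
- discrepancy minimization;
- binary Closest String.

Their ILP Hypothesis asserts that it is attainable for none. Our algorithm attains it for all of them (Section 5).

On the side of theory, the square has a concrete source. An optimal integer solution can lie at distance $\mu^{\Omega(m)}$ from the optimum of the relaxation, and the dynamic program that searches to distance $D$ has about $(D\Delta)^m$ states. A better proximity bound therefore cannot remove the square. We instead compute many starting points, one of which is much closer. By Lemma 2 it suffices to treat
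$$\min\{c\cdot x:\ Ax=b,\ x\in\{0,1\}^n\},\qquad n\le\mu^{O(m)}.\tag{2}$$

**Theorem 1.** *Given IP (2), one can compute in time $\mu^{O(m^{3/2})}|I|^{O(1)}$ a list of at most $\mu^{O(m^{3/2})}$ vectors in $\{0,1\}^n$ with the following property. If (2) is feasible, then some optimal solution is within Hamming distance $\mu^{O(\sqrt m)}$ of a vector on the list.*

**Remark.** We do not reach $\mu^{O(m)}$. Under the Exponential Time Hypothesis there is no $2^{o(m\log m)}|I|^{O(1)}$ algorithm for $\Delta=1$ [13]. The gap between $m\log m$ and $m^{3/2}\log m$ remains open.

**Related work.** Papadimitriou [17] gave the first pseudopolynomial algorithm for fixed $m$. Eisenbrand and Weismantel [7] introduced the Steinitz Lemma to this problem, and Jansen and Rohwedder [10] improved the case without upper bounds. Rohwedder and Węgrzycki [19] obtained a bound of the form $(n')^{O(m)}$ for 0/1 matrices with $n'$ distinct columns, which is still $2^{O(m^2)}$ in the worst case. For $m=1$, additive combinatorics has led to nearly quadratic dependence on $\Delta$ [2, 4, 11].

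Our proof has parallels with the decomposition technique of Chen, Chen and Zhang [3] for combinatorial 4-block $n$-fold IPs. That technique has three ingredients:

- The Steinitz Lemma is applied after appending coordinates, so that partial sums stay proportional in quantities that the constraints do not record.
- A vector is built "cross-position", from pieces found elsewhere that have the same effect on the constraints.
- Coordinates are divided into tight ones and ones with ample room, and a counting argument shows that the tight ones obstruct few pieces.

In [3] the block structure supplies the extra coordinates and the interchangeable pieces. IP (1) has no blocks, so we have to compute both. A different colorful Steinitz Lemma appears in [16]. General 4-block IPs have since been shown to be fixed-parameter tractable [9, 14].

We borrow from several works. The bound on dissociated sets is the pigeonhole argument of [6]. Exchanging against a robust set of cheap items is the idea behind the knapsack proximity results [2, 4]. Reserving such items in advance is a form of absorption [18]. Passing to a lattice in which only short relations survive is in the spirit of Freiman dimension and of [5].

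## 2 Notations and Preliminaries

**Notations.** The indices $i\in[n]=\{1,\dots,n\}$ of (2) are called *items*, and $a_i$ is the column of item $i$. For a set $S$ of items, $A_S$ and $x_S$ denote restrictions. A vector indexed by a subset is padded with zeros when needed. Running times suppress factors polynomial in $|I|$.

**The Steinitz Lemma.**

**Lemma 1** ([8]). *Let vectors of norm at most 1 in a $d$-dimensional normed space have sum $v$. They can be ordered so that every partial sum is within distance $d$ of the segment from $0$ to $v$.*

**Packing.** Consider a subset of a ball of radius $\rho$ in a $k$-dimensional normed space whose points have pairwise distances greater than $\delta$. By comparing volumes, it has at most $(1+2\rho/\delta)^k$ points. If it is maximal, it has at least $(\rho/\delta)^k$ points.

**Shortest vectors.** A Euclidean shortest nonzero vector of a rational lattice of rank $d$ can be computed deterministically in time $2^{O(d)}$ times a polynomial in the encoding length [15].

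**Binary variables.** The next lemma is a standard consequence of proximity. Its proof is in Appendix A.

**Lemma 2.** *In time $\mu^{O(m)}$, IP (1) reduces to IP (2) with the same $m$ and $\Delta$.*

**Dissociated sets.** A set $Y$ of items is *dissociated* if $A_Y\epsilon\ne0$ for every nonzero $\epsilon\in\{0,\pm1\}^Y$. It *spans* item $i$ if $a_i=A_Y\epsilon$ for some $\epsilon\in\{0,\pm1\}^Y$. If $Y$ is dissociated and does not span $i$, then $Y\cup\{i\}$ is dissociated.

Let $r$ be the least positive integer with $2^r>(2r\Delta+1)^m$. Then $3\le r=O(m\log\mu)$. The subset sums of a dissociated set are distinct, so such a set has fewer than $r$ items. Whether it spans an item can be tested in time $3^r\le\mu^{O(m)}$.

**Parameters.** Put $K=\mu^{\lceil\sqrt m\rceil}$, and let $T$ be the least positive integer with $K^T>(4r(T+1)\Delta+1)^m$. Since $r\le\mu^{O(1)}$, we have $T=O(\sqrt m)$. Define
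$$\rho_j=2r(T+1-j),\quad L=8K(\rho_0+r),\quad h=12r^5KL,\quad \lambda=\frac h{3r},\quad \sigma=1000r^3h .$$
The numbers $K,L,h,\lambda,\sigma$ are all $\mu^{O(\sqrt m)}$.

## 3 Structural Results for IPs with Few Constraints

This section proves Theorem 1. We begin with an instance that shows what additional coordinates can do.

**Example.** Take $2^j$ items of type $j$ for $0\le j<m$, and $2^m-1$ items of type $m$. Let $n_j$ count the chosen items of type $j$. Impose $2n_{j-1}-n_j=0$ for $j\in[m]$, and maximize the number of chosen items. The relaxation takes every item of type $m$, but the only integer solution is zero. If we append $n_0$ as a new coordinate and guess its value, the relaxation becomes exact.

**A high level overview of the proof of Theorem 1.** We shrink the set of undecided items in $O(\sqrt m)$ rounds. Progress is measured by the number of short vectors in the lattice generated by these items. Initially this number is $\mu^{O(m)}$.

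In each round we call an item *plentiful* if it can be imitated, in many disjoint ways, by items that the relaxation is free to move. The remaining items are *scarce*, and nearly optimal fractional points change few of them. We then append coordinates so that every short lattice vector is a short integer combination of plentiful items.

Suppose these operations do not reduce the number of short vectors by a factor $K$. Then a Steinitz walk from the relaxation to an integer solution visits fewer than $K$ essentially different places. All but fewer than $K$ of its steps can be replaced by plentiful items, which gives a nearby solution. If the number does fall by a factor $K$, we set the scarce items aside and continue.

The exact contribution of the scarce items is unknown, and branching on it in every round would again cost $\mu^{O(m^2)}$. We try all its values, but recurse only on representatives of clusters of similar values. The resulting branching factors telescope.

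### 3.1 Liftings

Let $R\subseteq[n]$, and let $M$ be a rational matrix with columns $M_i$ for $i\in R$. Let $V$ be its column space and $\Gamma=M\mathbb Z^R$ its lattice. Give $V$ the norm
$$\|v\|=\min\{\|w\|_1: Mw=v\}.$$
Its unit ball $C$ is the convex hull of $0$ and the vectors $\pm M_i$. Write $\Gamma(\rho)=\Gamma\cap\rho C$ and $N(\rho)=|\Gamma(\rho)|$.

We call $(R,M)$ a *lifting* if there is a linear map $\pi:V\to\mathbb R^m$ such that

- $\pi M_i=a_i$ for all $i\in R$, and
- every nonzero $v\in\Gamma\cap\ker\pi$ has $\|v\|>L$.

For example, $([n],A)$ is a lifting. Every lifting has the following properties.

**(F1)** If $w\in\mathbb Z^R$, $\|w\|_1\le L$ and $Aw=0$, then $Mw=0$. So a relation by which a dissociated set spans an item also holds for the columns of $M$. Applying this to a maximal dissociated subset of $R$ gives $\dim V<r$.

**(F2)** Every point of $V$ is within distance $r$ of $\Gamma$. To see this, round its coefficients in a basis of columns.

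**(F3)** $N(\rho)\le(2\rho\Delta+1)^m$ for $\rho\le L/2$, because $\pi$ is injective on $\Gamma(\rho)$.

**(F4)** $N(\alpha\rho)\le(1+2\alpha)^{\dim V}N(\rho)$ for $\alpha,\rho>0$. Indeed, take a maximal subset of $\Gamma(\alpha\rho)$ with pairwise distances greater than $\rho$. The translates of $\Gamma(\rho)$ by its points cover $\Gamma(\alpha\rho)$.

**Lemma 3.** *Let $Q\subseteq V$ be a polytope, given as a linear image of a rational polyhedron. Then $\Gamma\cap Q$ can be listed in time polynomial in $|\Gamma\cap(Q+2rC)|$ and the encoding length.*

The proof is in Appendix A. The next lemma appends coordinates, and shows that each one divides the number of short vectors by $K$. Primed symbols refer to $(R',M')$.

**Lemma 4.** *Let $(R,M)$ be a lifting and $R'\subseteq R$. In time $\mu^{O(m)}$ one can compute a lifting $(R',M')$, a set $J\subseteq R'$ with $|J|<r$, and a linear map $\psi:V'\to V$ with $\psi M'_i=M_i$ for $i\in R'$. With $k=\dim\ker\psi$, they satisfy:*

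1. *Every nonzero $v\in\Gamma'\cap\ker\psi$ has $\|v\|'>L$.*
2. *For every $v\in\Gamma'(2\rho_0)$ there is $g\in\mathbb Z^J$ with $\psi v=M_Jg$ and $\|g\|_1\le r^2L$.*
3. *$N(\rho+r)\ge K^kN'(\rho)$ for $0\le\rho\le\rho_0$.*

*Proof.* Let $J$ be a maximal dissociated subset of $R'$. By (F1), for each $i\in R'$ we can write $M_i=M_J\kappa_i$ with $\kappa_i\in\{0,\pm1\}^J$. For $i\in J$ we take $\kappa_i$ to be the unit vector.

Let $\Lambda=\mathbb Z^J\cap\ker M_J$. Starting from $F=\{0\}$, we enlarge a subspace $F\subseteq\mathbb R^J$. As long as some $g\in\Lambda\setminus F$ has Euclidean distance at most $rL$ from $F$, replace $F$ by $F+\mathbb Rg$. There are fewer than $r$ steps, each a shortest vector computation in the projection of $\Lambda$ to $F^\perp$.

The added vectors have Gram–Schmidt lengths at most $rL$. By successive rounding [1], any vector can be changed by an integer combination of them so that its component in $F$ has length at most $r^{3/2}L/2$. In particular, the added vectors can themselves be taken of length at most $r^2L$.

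Let $\Pi$ be the orthogonal projection onto $F^\perp$. Put $M'_i=\Pi\kappa_i$ and $\psi v=M_Jv$. Then $V'=F^\perp$ and $\Gamma'=\Pi\mathbb Z^J$. Since $F\subseteq\ker M_J$, we have $\psi M'_i=M_i$. Thus $\psi$ maps $\Gamma'$ into $\Gamma$ and does not increase norms. Also $\|v\|_2\le\sqrt r\,\|v\|'$, because $\|M_i'\|_2\le\sqrt r$. The encoding length of $M'$ is $\mu^{O(m)}$, whatever that of $M$ was.

*Part 1.* We have $\Gamma'\cap\ker\psi=\Pi\Lambda$. By the stopping rule, its nonzero vectors have Euclidean length greater than $rL$, and hence norm greater than $L$.

It follows that $(R',M')$ is a lifting, with $\pi'=\pi\psi$. Indeed, a nonzero $v\in\Gamma'\cap\ker\pi'$ either lies in $\ker\psi$ or satisfies $\|v\|'\ge\|\psi v\|>L$.

*Part 2.* Write $v=\Pi g$ with $g\in\mathbb Z^J$, and reduce the component of $g$ in $F$ as above. Then $\psi v=M_Jg$, and
$$\|g\|_1\le\sqrt r\,\|g\|_2\le r(2\rho_0+rL/2)\le r^2L .$$

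*Part 3.* In the ball of radius $L/4$ in $\ker\psi$, choose a maximal set of points with pairwise distances greater than $2(\rho+r)$. It has at least $(L/(8(\rho+r)))^k\ge K^k$ points. By (F2), each such point $p$ has a point $\gamma_p\in\Gamma'$ within distance $r$.

The set $\gamma_p+\Gamma'(\rho)$ lies within distance $\rho+r$ of $p$, so these sets are pairwise disjoint. Their union has diameter at most $L/2+2(\rho+r)\le L$. By part 1, $\psi$ is injective on the union. Since $\psi p=0$, the image lies in $\Gamma(\rho+r)$. ∎

### 3.2 Plentiful and scarce items

Fix a lifting $(R,M)$. For a *target* $t\in\Gamma\cap M[0,1]^R$ and a *budget* $\beta>0$, put
$$\mathrm{lp}(t)=\min\{c\cdot z: z\in[0,1]^R,\ Mz=t\},$$
$$P(t,\beta)=\{z\in[0,1]^R: Mz=t,\ c\cdot z\le \mathrm{lp}(t)+\beta\}.$$
Since $\dim V<r$, a vertex of $P(t,\beta)$ has at most $r$ fractional coordinates. If some coordinates are fixed first, the same holds for the remaining ones.

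A *deviation function* is a function $f(z)=\sum_{i\in S}|z_i-\zeta_i|$ with $S\subseteq R$ and $\zeta\in\{0,1\}^R$. On $[0,1]^R$ it is affine and nonnegative. Let $f[t,\beta]$ be its maximum over $P(t,\beta)$. Shrinking the polytope towards an optimum of the relaxation gives
$$f[t,\alpha\beta]\le\alpha f[t,\beta]\qquad(\alpha\ge1).\tag{3}$$

**Lemma 5.** *In time $\mu^{O(m)}$ one can compute disjoint dissociated sets $Y_1,\dots,Y_{3h}\subseteq R$, called* layers*, a set $R'\subseteq R$, a vector $\xi\in\{0,1\}^R$ and a point $z^*\in P(t,\beta)$. With $Y$ denoting the union of the layers, they satisfy:*

1. *Each item of $R'$ is spanned by at least $2h$ layers. Each item of $Y_j$ is spanned by each of $Y_1,\dots,Y_{j-1}$.*
2. *$\frac1{3r}\le z_i^*\le1-\frac1{3r}$ for $i\in Y$, and $z^*$ has at most $r$ fractional coordinates outside $Y$.*
3. *$\sum_{i\in R\setminus R'}|z_i-\xi_i|\le3rh$ for every $z\in P(t,\beta)$.*

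The items of $R'$ are the plentiful ones.

*Proof.* Take a vertex $z^0$ of $P(t,\beta)$, put $\xi=\lfloor z^0\rfloor$, and start with empty layers. Repeat the following round.

Let $R'$ be the set of items of $R$ currently spanned by at least $2h$ layers. Find a vertex $z$ of $P(t,\beta)$ that maximizes
$$\sum_{i\in R\setminus(R'\cup Y)}|z_i-\xi_i|.$$
If the maximum is less than $h+2r$, stop. Otherwise, since $z$ and $z^0$ each have at most $r$ fractional coordinates, there are $h$ items outside $R'\cup Y$ with $\{z_i,z_i^0\}=\{0,1\}$. Insert them one at a time, each into the first layer that does not span it.

Such a layer exists. At the start of the round more than $h$ layers did not span the item, and fewer than $h$ layers have changed since. The layers stay dissociated and only grow, so part 1 holds.

Since $|Y|\le3h(r-1)$, at most $3(r-1)$ rounds make insertions. Let $\bar z$ be the average of $z^0$ and the vertices used in those rounds. It lies in $P(t,\beta)$ and satisfies the inequalities in part 2. Let $z^*$ be a vertex of $\{z\in P(t,\beta):z_Y=\bar z_Y\}$. This gives part 2.

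Finally, the sum in part 3 is at most $h+2r+|Y|\le3rh$. ∎

The *survey* of $(t,\beta)$ consists of the output of Lemma 5, together with the output of Lemma 4 for the resulting set $R'$. At depth $j$, where $0\le j<T$, we call the survey *reducing* if
$$N'(\rho_{j+1})\le N(\rho_j)/K,$$
and *stable* otherwise. By Lemma 3 and (F3), this can be decided in time $\mu^{O(m)}$.

### 3.3 Shortening a Steinitz walk

The following lemma resembles the cross-position step of [3].

**Lemma 6.** *Suppose the survey of $(t,\beta)$ is stable at depth $j$. Let $x$ minimize $c\cdot x$ over $\{x\in\{0,1\}^R:Mx=t\}$. Then:*

1. *There is $x'\in\{0,1\}^R$ with $Mx'=t$ and $c\cdot x'\le c\cdot x+12r^2\beta$ that differs from $z^*$ in at most $3rh$ coordinates.*
2. *$f(x)\le13r^2f[t,\beta]+3rh$ for every deviation function $f$.*

*Proof.* **Step 1: reserving replacements.** Put $p=2r^2KL$. Each $i\in J$ is spanned by at least $h$ of the upper layers $Y_{h+1},\dots,Y_{3h}$, and $2|J|p\le h$. So for each $i\in J$ and each sign we can choose $p$ vectors $\epsilon$ with entries in $\{0,\pm1\}$ and $M\epsilon=\pm M_i$, with all chosen vectors supported in different upper layers. Call these vectors *replacements*.

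Let $S$ be the union of their supports, so $|S|\le2r^2p=h/(3r)$. For $i\in S$, put $y_i=0$ if the replacement containing $i$ has entry $+1$ there, and $y_i=1$ otherwise. Any set of replacements can be added to a binary vector having these values on $S$.

Each $i\in S$ is spanned by each of $Y_1,\dots,Y_h$. Averaging these representations gives a vector $w^i$, supported on those layers, with $Mw^i=M_i$ and $\|w^i\|_\infty\le1/h$. With $e_i$ the unit vector, define
$$\delta=\sum_{i\in S}(y_i-z_i^*)(e_i-w^i).$$
Then $M\delta=0$ and $\delta$ is supported on $Y$. Its entries are at most $1$ in absolute value, and at most $1/(3r)$ outside $S$.

By Lemma 5(2), both $z^*+\delta$ and $z^*-\delta/(3r)$ lie in $[0,1]^R$. The second point has cost at least $\mathrm{lp}(t)$, so $c\cdot\delta\le3r\beta$. Hence $z^*+\delta\in P(t,(3r+1)\beta)$.

In this polytope, fix the coordinates in $S$, and the integral coordinates of $z^*$ outside $Y$, at their values in $z^*+\delta$. All the fixed values are integral. Take a vertex $z^{**}$ of what remains, and round each coordinate to a nearest integer. The resulting $y\in\{0,1\}^R$ has the prescribed values on $S$, and $\|t-My\|\le r/2$.

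**Step 2: shortening the walk.** Apply Lemma 1 to the vectors $(x_i-y_i)M_i$ with $x_i\ne y_i$. We obtain partial sums
$$s_0=0,\ s_1,\ \dots,\ s_D=t-My,$$
all in $\Gamma(2r)$. Put $\rho=\rho_{j+1}$ and $i_1=0$. Given $i_\nu$, let $i'_\nu$ be the largest index with
$$s_{i'_\nu}-s_{i_\nu}\in\psi\Gamma'(2\rho).$$
If $i'_\nu=D$, stop and put $q=\nu$. Otherwise put $i_{\nu+1}=i'_\nu+1$.

By the maximality of each $i'_\nu$, the sets $s_{i_\nu}+\psi\Gamma'(\rho)$ are pairwise disjoint. Each has $N'(\rho)$ elements by Lemma 4(1), and all lie in $\Gamma(\rho+2r)=\Gamma(\rho_j)$. Stability therefore gives $q<K$. Now
$$t-My=\sum_{\nu=1}^{q}(s_{i'_\nu}-s_{i_\nu})+\sum_{\nu=2}^{q}(s_{i_\nu}-s_{i_\nu-1}).$$
By Lemma 4(2), the first sum equals $M_Jg$ for an integer vector $g$ with $\|g\|_1\le r^2KL$. The second sum consists of fewer than $K$ steps, each changing a different coordinate from $y_i$ to $x_i$.

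Apply these steps to $y$, and discard the fewer than $K$ replacements that they touch. For each item of $J$ and each sign, at least $p-K\ge\|g\|_1$ replacements remain. Add replacements with total effect $M_Jg$. The result is a binary vector $x'$ with $Mx'=t$. It differs from $z^*$ in at most $|Y|+r+K\le3rh$ coordinates.

**Step 3: comparing costs.** Put
$$z'=\tfrac12(z^*+z^{**}),\qquad z''=z'+\tfrac1{6r}(x-x').$$
Then $z'\in P(t,2r\beta)$. The point $z''$ is the average of
$$z^*+\tfrac1{3r}(x-x')_Y\qquad\text{and}\qquad z^{**}+\tfrac1{3r}(x-x')_{R\setminus Y}.$$
The first lies in $[0,1]^R$ by Lemma 5(2). For the second, if $i\notin Y$ and $x_i\ne x'_i$, then $x'_i=y_i$. So $z_i^{**}$ is at distance at least $1/2$ from $x_i$, and there is room to move towards $x_i$. Thus $z''\in[0,1]^R$, and $Mz''=t$.

From $c\cdot z''\ge\mathrm{lp}(t)$ we get $c\cdot(x'-x)\le12r^2\beta$. This proves part 1.

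The optimality of $x$ gives $c\cdot x\le c\cdot x'$, so $z''\in P(t,2r\beta)$. By (3),
$$f(x)-f(x')=6r\bigl(f(z'')-f(z')\bigr)\le6r\,f[t,2r\beta]\le12r^2f[t,\beta].$$
Also $f(x')\le f(z^*)+3rh\le f[t,\beta]+3rh$. Adding the two inequalities proves part 2. ∎

### 3.4 Sharing a survey between nearby targets

The *neighborhood* of the survey of $(t,\beta)$ is the convex set $t+\lambda\,\psi(C')$. Here $\psi(C')$ is the convex hull of $0$ and the vectors $\pm M_i$ for plentiful $i$.

**Lemma 7.** *Suppose $\beta_1\le\beta_2$, and the neighborhoods of the surveys of $(t_1,\beta_1)$ and $(t_2,\beta_2)$ intersect. Then $f[t_1,\beta_1]\le9f[t_2,\beta_2]$ for every deviation function $f$.*

*Proof.* Let $z_1^*,z_2^*$ be the points given by Lemma 5, and put $v_i=\mathrm{lp}(t_i)$.

Each plentiful item is spanned by $2h$ disjoint layers. Averaging these representations, we can write a common point of the neighborhoods as
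$$t_1+Mw_1=t_2+Mw_2,$$
where $w_i$ is supported on the layers of the $i$-th survey and $\|w_i\|_\infty\le\lambda/(2h)=1/(6r)$. Thus $z_i^*\pm2w_i\in[0,1]^R$.

The point $\frac12\bigl((z_1^*-w_1)+(z_2^*+w_2)\bigr)$ lies in $[0,1]^R$ and is mapped to $t_1$ by $M$. Its cost is therefore at least $v_1$, which gives
$$v_1+c\cdot(w_1-w_2)\le v_2+\beta_1+\beta_2.\tag{4}$$

For $z\in P(t_1,\beta_1)$ put
$$\tilde z=\tfrac13\bigl(z+(z_1^*+2w_1)+(z_2^*-2w_2)\bigr).$$
Then $\tilde z\in[0,1]^R$ and $M\tilde z=t_2$. By (4),
$$c\cdot\tilde z\le\tfrac13\bigl(2v_1+2\beta_1+v_2+\beta_2+2c\cdot(w_1-w_2)\bigr)\le v_2+3\beta_2 .$$
Since $f$ is affine and nonnegative, (3) gives $f(z)\le3f(\tilde z)\le3f[t_2,3\beta_2]\le9f[t_2,\beta_2]$. ∎

### 3.5 Proof of Theorem 1

**The search tree.** A node consists of

- a lifting $(R,M)$;
- a polytope $Q\subseteq M[0,1]^R$, whose points in $\Gamma$ are the targets of the node;
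- a binary vector $\eta$ indexed by $[n]\setminus R$.

The root has the lifting $([n],A)$ and $Q=\{b\}\cap A[0,1]^n$. We use the budgets $2^i/(13r^2)$ for $i=0,1,\dots$, up to the first one that is at least $\|c\|_1$. A node at depth $j$ is processed as follows.

1. List its targets, and compute the survey of every target at every budget.
2. If the survey of $t$ at the smallest budget is stable, add $(\eta,\lfloor z^*\rfloor)$ to the output list, using $z^*$ from that survey. Otherwise call $t$ *open*. Let $\beta(t)$ be the largest budget whose survey is reducing, and assign that survey to $t$.
3. Scan the open targets in nonincreasing order of $\beta(t)$. Select a target if its neighborhood is disjoint from those of the targets already selected.
4. Create a child for each selected target $t$. Its lifting is $(R',M')$ from the survey of $t$. Its binary vector extends $\eta$ by $\xi_{R\setminus R'}$. Its polytope is
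$$Q'=\bigl\{M'y:\ y\in[0,1]^{R'},\ \|M_{R'}y+M_{R\setminus R'}\xi_{R\setminus R'}-t\|\le\sigma\bigr\}.$$

**Depth.** For a non-root node $W$, let $k_W$ be the number $k$ from Lemma 4 in the survey that created it. That survey is reducing. Together with Lemma 4(3), this gives
$$N'(\rho_{j+1})\le N(\rho_j)\,K^{-\max\{1,k_W\}}.$$
At the root, $N(\rho_0)\le(2\rho_0\Delta+1)^m<K^T$. Every count $N(\rho)$ is at least 1. So along every path from the root,
$$\sum_W\max\{1,k_W\}<T.\tag{5}$$
Hence all depths are less than $T$, and $\dim V\le m+T$ at every node.

**Correctness.** Fix an optimal solution $x$ of (2). Call a node at depth $j$ *good* if $Mx_R\in Q$ and $x_{[n]\setminus R}$ differs from $\eta$ in at most $j\sigma$ coordinates. The root is good.

Consider a good node and its target $t=Mx_R$. Since $My=t$ implies $A_Ry=A_Rx_R$, the vector $x_R$ is a cheapest binary solution of $My=t$.

Suppose $t$ is not open. Lemma 6(1), at the smallest budget, gives $x'$ with $c\cdot x'<c\cdot x_R+1$. Costs are integral, so $(x_{[n]\setminus R},x')$ is optimal for (2). It is within distance $j\sigma+3rh\le T\sigma$ of the vector added in step 2.

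Suppose $t$ is open. We claim that every deviation function satisfies
$$f(x_R)\le26r^2f[t,\beta(t)]+3rh.\tag{6}$$
If $\beta(t)$ is the largest budget, then $x_R\in P(t,\beta(t))$ and the claim is immediate. Otherwise the survey at budget $2\beta(t)$ is stable, and (6) follows from Lemma 6(2) and (3).

By step 3, there is a selected target $\bar t$, possibly $t$ itself, whose neighborhood meets that of $t$ and which has $\beta(\bar t)\ge\beta(t)$. Take $R'$ and $\xi$ from the survey of $\bar t$, and let $f(z)=\sum_{i\in R\setminus R'}|z_i-\xi_i|$. By (6), Lemma 7 and Lemma 5(3),
$$f(x_R)\le26r^2\cdot9\cdot3rh+3rh\le\sigma-2\lambda .$$
Moreover $\|t-\bar t\|\le2\lambda$. Therefore
$$\|M_{R'}x_{R'}+M_{R\setminus R'}\xi_{R\setminus R'}-\bar t\,\|\le f(x_R)+\|t-\bar t\|\le\sigma,$$
and the child of $\bar t$ is good.

The depth is bounded, so the first case eventually occurs. The list thus contains a vector within distance $T\sigma=\mu^{O(\sqrt m)}$ of an optimal solution.

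**Size of the tree.** For a node $U$, computed in its own lifting, put
$$\theta(U)=|\Gamma\cap(Q+\lambda C)|,\qquad \omega(U)=N(\lambda).$$
Let
$$G=\max\bigl\{1+4(n+\lambda),\ (3+2\sigma/\lambda)^{m+T}\bigr\}.$$
Since $\sigma/\lambda=3000r^4$, we have $G=\mu^{O(m)}$.

Let $W$ be a child of $U$. By Lemma 4(1) and the packing bound, each fiber of $\psi$ contains at most $G^{k_W}$ points of $\Gamma'(n+\lambda)$. We use this twice.

First, the neighborhood of the target $t$ that created $W$ contains $t+\psi\Gamma'(\lambda)$. This set has at least $\omega(W)G^{-k_W}$ points, all in $\Gamma$. The selected neighborhoods are disjoint subsets of $Q+\lambda C$, so
$$\sum_{W\text{ child of }U}\omega(W)G^{-k_W}\le\theta(U).\tag{7}$$

Second, the points counted by $\theta(W)$ lie in $\Gamma'(n+\lambda)$. The map $\psi$ sends them into a translate of $\Gamma(\sigma+\lambda)$, centered at $t-M_{R\setminus R'}\xi_{R\setminus R'}$. By (F4),
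$$\theta(W)\le G^{k_W}N(\sigma+\lambda)\le G^{k_W+1}\omega(U).\tag{8}$$

Combining (7) and (8) gives
$$\sum_{W\text{ child of }U}\theta(W)\,\omega(W)\,G^{-2k_W-1}\le\theta(U)\,\omega(U).$$
Iterate this inequality from the root. By (5), the exponents $2k_W+1$ add up to at most $3T$ along any path. At the root, both $\theta$ and $\omega$ are at most $(2\lambda\Delta+1)^m$. Since $\omega\ge1$, for each depth $j$ we obtain
$$\sum_{U\text{ at depth }j}\theta(U)\le G^{3T}(2\lambda\Delta+1)^{2m}=\mu^{O(m^{3/2})}.$$

A node $U$ has at most $\theta(U)$ targets, and hence at most that many children and output vectors. Because $\lambda\ge2r$, Lemma 3 lists the targets in time polynomial in $\theta(U)$ and $\mu^m$. Each survey takes time $\mu^{O(m)}$, and each disjointness test is a linear program. Encoding lengths do not accumulate with the depth, by the bound in the proof of Lemma 4. The total time is $\mu^{O(m^{3/2})}|I|^{O(1)}$. ∎

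## 4 Algorithms

It remains to search around each vector on the list.

**Theorem 2.** *IP (1) can be solved deterministically in time $(2m\Delta)^{O(m^{3/2})}|I|^{O(1)}$.*

*Proof.* Apply Lemma 2 and compute the list of Theorem 1. Fix a vector $y$ on the list. Flipping item $i$ changes $Ay$ by $(1-2y_i)a_i$ and the cost by $(1-2y_i)c_i$.

Process the items in order. For each vector in $\mathbb Z^m\cap[-T\sigma\Delta,T\sigma\Delta]^m$, keep a cheapest set of flips with that sum, among those whose partial sums stay in this box. Finally, read off the entry for $b-Ay$, if there is one.

Every solution found is feasible, and every set of at most $T\sigma$ flips is considered. By Theorem 1, the best solution over all $y$ is optimal. If none is found, the program is infeasible. Each table has $n(2T\sigma\Delta+1)^m=\mu^{O(m^{3/2})}$ entries. ∎

## 5 Applications in Covering and Closest String

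We describe the problems first.

- In weighted *Set Multicover*, we are given $n$ sets with costs over a universe of $m$ elements, and a demand for each element. We seek a cheapest subfamily that covers each element at least as often as its demand.
- In weighted *Set Multipacking*, the demands are upper bounds and the total weight is maximized.
- In *discrepancy minimization*, we are given $m$ subsets of $[n]$. We seek a coloring of $[n]$ by $\pm1$ that minimizes the largest absolute sum over a set.
- In binary *Closest String*, we are given $m$ strings of length $n$. We seek a string that minimizes the largest Hamming distance to them.

The previous bounds for these problems were $2^{O(m^2\log m)}|I|^{O(1)}$ [7, 12, 19].

**Theorem 3.** *For $m\ge2$, each of these four problems can be solved in time $2^{O(m^{3/2}\log m)}|I|^{O(1)}$.*

*Proof.* Each problem reduces to IP (1) with $m$ rows and $\Delta\le2$, so Theorem 2 applies. In every case $x\in\{0,1\}^n$.

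For covering and packing, use the incidence matrix and one bounded slack variable per element.

For discrepancy, let $A$ be the incidence matrix. For each $D\in\{0,\dots,n\}$, test the feasibility of $2Ax+y=A\mathbf 1$ with $-D\le y_j\le D$.

For Closest String with strings $s^1,\dots,s^m$, minimize $D$ subject to
$$\|s^j\|_1+\sum_{i}(1-2s_i^j)x_i+y_j=D\qquad(j\in[m]),$$
where $0\le y_j\le n$ and $0\le D\le n$. ∎

In the same way, $m$-dimensional knapsack with weights at most $\Delta$, arbitrary profits and arbitrary multiplicities is solvable in time $(2m\Delta)^{O(m^{3/2})}|I|^{O(1)}$.

## References

[1] L. Babai. On Lovász' lattice reduction and the nearest lattice point problem. *Combinatorica* 6, 1986.

[2] K. Bringmann. Knapsack with small items in near-quadratic time. *STOC* 2024.

[3] H. Chen, L. Chen, G. Zhang. FPT algorithms for a special block-structured integer program with applications in scheduling. arXiv:2107.01373, 2021.

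[4] L. Chen, J. Lian, Y. Mao, G. Zhang. Faster algorithms for bounded knapsack and bounded subset sum via fine-grained proximity results. *SODA* 2024.

[5] D. Conlon, J. Fox, H. T. Pham. Homogeneous structures in subset sums and non-averaging sets. Preprint, 2023.

[6] F. Eisenbrand, G. Shmonin. Carathéodory bounds for integer cones. *Operations Research Letters* 34, 2006.

[7] F. Eisenbrand, R. Weismantel. Proximity results and faster algorithms for integer programming using the Steinitz Lemma. *ACM Transactions on Algorithms* 16, 2020.

[8] V. S. Grinberg, S. V. Sevast'yanov. Value of the Steinitz constant. *Functional Analysis and Its Applications* 14, 1980.

[9] K. Jansen, F. Ohnesorge, C. Wambsganz. A fixed-parameter algorithm for 4-block integer programming. arXiv:2609.23711, 2026.

[10] K. Jansen, L. Rohwedder. On integer programming, discrepancy, and convolution. *Mathematics of Operations Research* 48, 2023.

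[11] C. Jin. 0-1 knapsack in nearly quadratic time. *STOC* 2024.

[12] D. Knop, M. Koutecký, M. Mnich. Combinatorial $n$-fold integer programming and applications. *Mathematical Programming* 184, 2020.

[13] D. Knop, M. Pilipczuk, M. Wrochna. Tight complexity lower bounds for integer linear programming with few constraints. *ACM Transactions on Computation Theory* 12, 2020.

[14] M. Koutecký, A. Lassota, K. Ligthart. 4-block integer programming is in FPT. arXiv:2609.26746, 2026.

[15] D. Micciancio, P. Voulgaris. A deterministic single exponential time algorithm for most lattice problems based on Voronoi cell computations. *SIAM Journal on Computing* 42, 2013.

[16] T. Oertel, J. Paat, R. Weismantel. A colorful Steinitz Lemma with applications to block integer programs. arXiv:2201.05874, 2022.

[17] C. H. Papadimitriou. On the complexity of integer programming. *Journal of the ACM* 28, 1981.

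[18] V. Rödl, A. Ruciński, E. Szemerédi. A Dirac-type theorem for 3-uniform hypergraphs. *Combinatorics, Probability and Computing* 15, 2006.

[19] L. Rohwedder, K. Węgrzycki. Fine-grained equivalence for problems related to integer linear programming. *ITCS* 2025.

## A Omitted Proofs from Sections 2 and 3

### A.1 Proof of Lemma 2

We use the proximity theorem of [7]: if (1) is feasible and $z$ is an optimal vertex of its linear relaxation, then some optimal integer solution $x$ satisfies $\|x-z\|_1\le m(2m\Delta+1)^m$.

Solve the relaxation, and report infeasibility if it is infeasible. Otherwise put $x^0=\lfloor z\rfloor$ and $D=m(2m\Delta+1)^m+m$. The vertex $z$ has at most $m$ fractional coordinates. So if (1) is feasible, some optimal solution is within $\ell_1$-distance $D$ of $x^0$.

For each variable $i$, create

- $\min\{D,u_i-x_i^0\}$ items with column $a_i$ and cost $c_i$;
- $\min\{D,x_i^0-l_i\}$ items with column $-a_i$ and cost $-c_i$.

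Take $b-Ax^0$ as the right-hand side. Every set of items with this sum yields a feasible solution of (1), whose cost is $c\cdot x^0$ plus the cost of the set. Some optimal solution arises from a set of at most $D$ items.

Items with equal columns can be exchanged. It therefore suffices to keep the $D$ cheapest items for each column. At most $D(2\Delta+1)^m=\mu^{O(m)}$ items remain. ∎

### A.2 Proof of Lemma 3

If $Q$ is empty there is nothing to list. Otherwise find a point of $Q$ and round it, as in (F2), to a point $v_0\in\Gamma\cap(Q+rC)$.

Let $v\in\Gamma\cap Q$, and write $v-v_0$ as a sum of vectors $\pm M_i$. The segment from $v_0$ to $v$ lies in $Q+rC$. By Lemma 1, the summands can be ordered so that the walk from $v_0$ to $v$ stays in $Q+2rC$.

A breadth-first search from $v_0$, with steps $\pm M_i$ and confined to $Q+2rC$, therefore reaches every point of $\Gamma\cap Q$. Membership in $Q$ and in $Q+2rC$ is tested by linear programming. ∎
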